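\documentclass{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,left=2.7cm,right=2.7cm,top=2.5cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\BS}{BS}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\dil}{dil}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\begin{center}
\textbf{\textsf{Vacuum magnetic fields with perfect flux surfaces around an arbitrary magnetic axis}}
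\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\noindent\textbf{Abstract:} We show that every real analytic embedded closed curve in $\R^3$ is the magnetic axis of a vacuum field whose lines lie on nested analytic tori filling a solid torus, with any prescribed Diophantine rotational transform. More generally, a vacuum field with an elliptic closed field line of Diophantine transform and non-circular cross sections can be given such perfect flux surfaces near that line, without changing the field or its first derivatives along it.

These fields lie exactly in the image of the Biot-Savart operator of a coil winding surface and are generated by currents all of whose lines are closed and poloidal. The proof is an iteration in which the obstructions to integrability are removed by the quadratic interaction of harmonic wave packets.}

\section{Introduction}
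A stellarator confines its plasma by means of currents which flow outside the plasma. In the coil winding surface (CWS) model these currents form a divergence-free tangent field $j$ on the boundary $S$ of a solid torus $\Omega$, and they generate the field
\begin{equation}\label{BS}
\BS_S(j)(x)=\frac1{4\pi}\int_S j(y)\times\frac{x-y}{|x-y|^3}\,d\sigma(y).
\end{equation}
Inside $\Omega$ this is a \emph{vacuum field}, i.e.\ it is curl- and divergence-free. Gerner \cite{G1} proved that, in the toroidal arrangement used in practice, the fields (\ref{BS}) are dense among the square integrable vacuum fields on a plasma domain $P\Subset\Omega$. Targets which extend beyond $\overline P$ can be approximated in every $C^k$-norm. The image itself was characterised in \cite{G2}.

These results take a good target field as given. The first thing one asks of a target is that its field lines wind with non-zero rotational transform on nested tori, the flux surfaces, which shrink to a closed curve, the magnetic axis. Arbitrarily small errors can break such surfaces into islands. An approximation theorem therefore leaves open the question which motivates it:

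\medskip\noindent\textit{For which shapes of the plasma can external currents produce perfectly nested flux surfaces?}

\medskip
Since the work of Grad \cite{Gr} it was doubted that this is possible for any shape without symmetry. Islands can be suppressed order by order or numerically \cite{Ca,HC}. The near-axis expansion yields formal flux surfaces around a general curve \cite{Me,JSL}, but it is ill-posed and is observed to diverge \cite{RJB}. Exact solutions are very recent. Equilibria with pressure and without continuous symmetry were found in \cite{GLT,La} and now exist in every knot type \cite{EPP}, but they carry currents inside the plasma. In the vacuum case L\'opez \cite{Lo} gave a closed formula for a field with transform $-1$, all of whose lines are closed. Sengupta et al.\ \cite{Se} found closed form families with magnetic shear, and others with constant irrational transform. These two works are the closest to ours. In both the axis is an output of the formula; in \cite{Se} it is a coordinate line of a system of confocal quadrics. They do not decide whether perfect flux surfaces are a privilege of special geometries. We show that they are not.

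\begin{thm}[First main result (informal version)]\label{T1}
Let $\gamma\subset\R^3$ be a real analytic embedded closed curve and let $\iota$ be a Diophantine number. Then $\gamma$ is the magnetic axis of a vacuum field whose flux surfaces foliate a solid torus around $\gamma$ analytically and all have rotational transform $\iota$.
\end{thm}

Every knot type occurs, and almost every real number is an admissible transform. No flux surface is rational, so every field line off the axis is dense in its surface. Theorem \ref{T1} follows from a stronger statement, see Theorem \ref{main} for its precise form.

\begin{thm}[Second main result (informal version)]\label{T2}
Let a vacuum field $B_0$ have an elliptic closed field line $\gamma$ with Diophantine transform, and suppose that the invariant ellipses around $\gamma$ are not all circles. Then there is a vacuum field $B=B_0+O(\dist(\cdot,\gamma)^2)$ with perfectly nested flux surfaces in a solid torus around $\gamma$.
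\end{thm}

Thus $B$ keeps the axis, the field strength on the axis, the elongation and rotation of the cross sections, and the transform. These are the data of a first order near-axis design. For instance, if $B_0$ is quasisymmetric to first order in the sense of \cite{GB}, then so is $B$. Higher order data are discussed in Remark \ref{jets}. For the Biot-Savart operator we obtain the following.

\begin{cor}\label{C1}
Let $B$ be one of the above fields and let $S=\partial\Omega$ be one of its flux surfaces. There is an analytic, nowhere vanishing, divergence-free current $j$ on $S$, all of whose lines are closed and poloidal, such that $\BS_S(j)=B$ in $\Omega$.
\end{cor}

Two limitations should be stated. The solid tori which we construct are thin, and we give no numerical bound on their radius. Their transform is constant. We do not know whether a non-constant profile can be prescribed around an arbitrary axis.

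Let us describe the method. By a theorem of R\"ussmann \cite{Ru}, an analytic area preserving map with a Diophantine elliptic fixed point is linearisable if all its Birkhoff invariants vanish. Cancelling these invariants one at a time by harmonic corrections is easy, and the difficulty is convergence, as in Treschev's problem on locally linearisable billiards \cite{Tr}. On a complex domain the natural correction is exponentially larger than its linear effect on the $j$-th invariant, so that a Newton scheme based on it would lose a fixed part of the domain at each step.

We use instead harmonic wave packets which oscillate along the field lines. Their linear effect on the return map is negligible. Their quadratic effect is only polynomially smaller than the square of their size, provided that two packets peak at the same point of the boundary of the complex domain. The heart of the proof is to find such points for every stage of the iteration (Lemma \ref{centres}) and to synthesise any prescribed Birkhoff invariants from them (Proposition \ref{key}). The errors which a stage creates at lower orders are anticipated by a fixed point argument.

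Several ingredients are borrowed. The quadratic effect of oscillating fields is the classical averaging mechanism of stellarator theory \cite{MS}, and iterating quadratic corrections goes back to Nash \cite{Na}. Splitting a covector into two null vectors is Calder\'on's idea \cite{Cal}. The conjugation step is the usual one of KAM theory.

\begin{center}\textbf{Structure of the paper}\end{center}
Section 2 fixes the notation. In section 3 we state the main theorem precisely, deduce Theorem \ref{T1} and Corollary \ref{C1} from it, and make two preliminary corrections of $B_0$. In section 4 we construct the wave packets and in section 5 we compute their effect on the return map. Section 6 contains the iteration and completes the proof. Appendix A collects what we need about the Cauchy problem for harmonic functions.

\section{Notation and definitions}
Let $\gamma:\R/\ell\Z\to\R^3$ be an analytic embedding parametrised by arc length. Let $e_1,e_2$ be an analytic periodic orthonormal frame of its normal bundle. We use the coordinates $x=\gamma(s)+x_1e_1(s)+x_2e_2(s)$ and put $w=x_1+ix_2$. A vacuum field near $\gamma$ has the form $B=\nabla\varphi$ with a multivalued harmonic potential $\varphi$. If $B$ is a positive multiple of $\gamma'$ along $\gamma$, its field lines near $\gamma$ solve
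\begin{equation}\label{FL}
\frac{dx_i}{ds}=\frac{B\cdot\nabla x_i}{B^s},\qquad B^s:=B\cdot\nabla s,\qquad i=1,2 .
\end{equation}
The return map $\Pi$ is the flow of (\ref{FL}) from $s=0$ to $s=\ell$. It preserves the magnetic flux through the section $s=0$.

\begin{defn}\label{ell}
The field line $\gamma$ is \emph{elliptic with transform $\iota$} if the solutions of the linearisation of (\ref{FL}) along $\gamma$ have the form
\[
w(s)=\hat\alpha(s)z+\hat\beta(s)\bar z,\qquad z\in\C,\qquad |\hat\alpha|>|\hat\beta|,
\]
where $\hat\alpha e^{-2\pi i\iota s/\ell}$ is periodic with winding number zero and $\hat\beta e^{2\pi i\iota s/\ell}$ is periodic. The images of the circles $|z|=\text{const}$ are the invariant ellipses. We call $\gamma$ \emph{non-circular} if $\hat\beta\not\equiv0$. The number $\iota$ is \emph{Diophantine} if there are $c,d>0$ with $|e^{2\pi il\iota}-1|\ge c|l|^{-d}$ for all $l\in\Z\setminus\{0\}$.
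\end{defn}
A change of frame changes $\iota$ by an integer.

\begin{defn}
A vacuum field $B$ has \emph{perfect flux surfaces with axis $\gamma$ and transform $\iota$} if $\gamma$ is elliptic with transform $\iota$ and there is an analytic embedding $\Psi:\{z\in\C:|z|\le1\}\times\R/\ell\Z\to\R^3$ with $\Psi(0,s)=\gamma(s)$, on whose image $B$ has no zeros, such that all curves $s\mapsto\Psi(e^{2\pi i\iota s/\ell}z,s)$ are field lines. The flux surfaces are the images of the tori $|z|=\text{const}$.
\end{defn}

All analytic objects are extended holomorphically. The dot product on $\C^3$ is bilinear, and $\xi$ is \emph{null} if $\xi\cdot\xi=0$. We write $u^*(x)=\overline{u(\bar x)}$. We replace $\bar z$ by an independent variable $\zeta$ and put $p=(z,\zeta)$, so that the real points are those with $\zeta=\bar z$. Further
\[
\D_\delta=\{|z|,|\zeta|\le1+\delta\},\quad R(p)=(e^{2\pi i\iota}z,e^{-2\pi i\iota}\zeta),\quad I=z\zeta,\quad z=e^{\rho+i\theta},\quad\zeta=e^{\rho-i\theta}.
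\]
For a holomorphic vector field $f=(f^z,f^\zeta)$ we define its \emph{twist} and \emph{dilation}
\[
\tw f=\frac1{2i}\Big\langle\frac{f^z}z-\frac{f^\zeta}\zeta\Big\rangle,\qquad\dil f=\frac12\Big\langle\frac{f^z}z+\frac{f^\zeta}\zeta\Big\rangle ,
\]
where $\langle\cdot\rangle$ is the mean over $\theta$. Both are power series in $I$, with real coefficients if $f$ is real. The resonant part of $f$ is $[f]=(z(\dil f+i\tw f),\zeta(\dil f-i\tw f))$.

For a series $T=\sum T_jI^j$ and $m\ge1$ we set
\[
W_m=\{j:m^2\le j<(m+1)^2\},\qquad|T|_m^2=\sum_{j\in W_m}|T_j|^2 .
\]
By Parseval's identity,
\begin{equation}\label{Cauchy}
|T|_m\le e^{-\delta m^2}\sup_{|I|=(1+\delta)^2}|T|\qquad(0<\delta\le1).
\end{equation}

\section{The field along the axis}
The following is our main result.
\begin{thm}\label{main}
Let $B_0$ be a vacuum field near $\gamma$ for which $\gamma$ is a non-circular elliptic field line with Diophantine transform $\iota$. Then there is a vacuum field $B$ on a neighbourhood of $\gamma$ which satisfies $B-B_0=O(|w|^2)$ and has perfect flux surfaces with axis $\gamma$ and transform $\iota$.
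\end{thm}

\subsection{Proof of Theorem \ref{T1} and Corollary \ref{C1}}
\begin{proof}[Proof of Theorem \ref{T1}]
By Theorem \ref{main} it suffices to make $\gamma$ a non-circular elliptic field line with transform $\iota$. The computation is essentially Mercier's \cite{Me}. Let $\kappa_3=e_1'\cdot e_2$. For any analytic periodic $\chi$, Lemma \ref{CK} gives a harmonic potential $s+\Re(\chi w^2)+O(|w|^3)$. Its linearised field line equation is $w'=2\bar\chi\bar w-i\kappa_3w$.

Fix a non-constant analytic periodic function $\upsilon>0$ and a number $\lambda\in\R$. Put $f=\sinh^2\upsilon/\cosh2\upsilon$, $\vartheta=\lambda f'$ and
\[
\vartheta_1(s)=\int_0^s\big((\vartheta'+2\kappa_3)f-\kappa_3\big),\qquad\hat\alpha=e^{i\vartheta_1}\cosh\upsilon,\qquad\hat\beta=e^{i(\vartheta-\vartheta_1)}\sinh\upsilon .
\]
Then $(\hat\alpha'+i\kappa_3\hat\alpha)/\overline{\hat\beta}=(\hat\beta'+i\kappa_3\hat\beta)/\overline{\hat\alpha}$, and this function is periodic. If we call it $2\bar\chi$, then $w=\hat\alpha z+\hat\beta\bar z$ solves the linearised equation. The transform is
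\[
\frac{\vartheta_1(\ell)}{2\pi}=\frac1{2\pi}\int_0^\ell\kappa_3(2f-1)\,ds-\frac\lambda{2\pi}\int_0^\ell(f')^2ds ,
\]
which takes every real value as $\lambda$ varies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
This is the virtual casing principle \cite{SZ}, see also \cite{RS}. Let $\mathcal N$ be the outward unit normal of $S$ and $j=B\times\mathcal N$. Extend $B|_\Omega$ by zero. Since $B$ is tangent to $S$, the extension is divergence-free, and its curl is the measure $j\,d\sigma$. Hence $j$ is divergence-free, and the extension equals $\BS_S(j)$ because both have the same curl and divergence and vanish at infinity.

The potential $\varphi$ restricts to a circle valued submersion on $S$, and $j\ne0$ is tangent to its level curves. These curves are closed. They are poloidal because $\varphi$ has a non-zero toroidal period and no poloidal period.
\end{proof}

\subsection{Two preliminary corrections}
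From now on $B_0$ is as in Theorem \ref{main}. Let $\psi_2=|z|^2$, regarded through Definition \ref{ell} as a quadratic form in $(x_1,x_2)$ with periodic coefficients. Let $\mathcal L$ be the derivative along the linearised flow. On cubic forms it has the Floquet multipliers $e^{\pm2\pi i\iota},e^{\pm6\pi i\iota}\neq1$. Hence there is a unique periodic cubic form $\psi_3$ with $B_0\cdot\nabla(\psi_2+\psi_3)=O(|w|^4)$. On an interval where $\hat\beta\ne0$, let $\mathbf e(s)$ be a continuous unit vector along the major axis of the invariant ellipse, and define
\begin{equation}\label{cdef}
\mathfrak c(s)=2\,\frac{\psi_3(\mathbf e)}{\psi_2(\mathbf e)}-\gamma''\cdot\mathbf e .
\end{equation}

\begin{lem}\label{zeros}
After adding a harmonic function of order $O(|w|^3)$ to the potential of $B_0$, the function $\mathfrak c$ has two distinct simple zeros $s^0,s^1$.
\end{lem}
\begin{proof}
Add a harmonic function $\Re(iANe^{iNs}w^3)+O(|w|^4)$, where $A>0$ and $N\in2\pi\Z/\ell$ is large. The change $\dot\psi$ of $\psi_3$ solves
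\[
\mathcal L\dot\psi=-|B_0|^{-1}\Re\big(iANe^{iNs}\,\nabla w^3\cdot\nabla\psi_2\big),
\]
with gradients taken in $(x_1,x_2)$. Integration by parts gives $\dot\psi=-A|B_0|^{-1}\Re(e^{iNs}\nabla w^3\cdot\nabla\psi_2)$, up to a term of size $O(A/N)$ whose $s$-derivative is $O(A)$. At $\mathbf e$ we have $\nabla w^3\cdot\nabla\psi_2=6\psi_2(\mathbf e)w(\mathbf e)^3$. So $\mathfrak c$ changes by $-12A|B_0|^{-1}\Re(e^{iNs}w(\mathbf e)^3)$, with the same errors.

Fix a compact interval on which $\hat\beta\neq0$, and choose $A$ with $12A/|B_0|\ge2\sup|\mathfrak c|+1$ there. For large $N$ the new function changes sign many times, and at each zero its derivative is of order $AN$.
\end{proof}

We make this correction once and for all, and we place the origin of $s$ away from $s^0$ and $s^1$. Corrections of order $O(|w|^4)$ do not affect $\mathfrak c$.

\begin{lem}\label{NF}
Let $J\ge1$ and $N>2J+1$. There are harmonic potentials $\varphi^\lambda$ and real polynomial maps $H^\lambda$, depending polynomially on $\lambda\in\R^J$, with the following properties. The potential $\varphi^\lambda$ differs from that of $B_0$ by $O(|w|^4)$, the linear part of $H^\lambda$ is given by $w=\hat\alpha(0)z+\hat\beta(0)\zeta$, and the return map $\Pi^\lambda$ satisfies
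\[
(H^\lambda)^{-1}\Pi^\lambda H^\lambda(p)=R(ze^{iT},\zeta e^{-iT})+O(|p|^N),\qquad T=\sum_{j=1}^J\lambda_jI^j .
\]
\end{lem}
\begin{proof}
As $\iota$ is irrational, Poincar\'e--Dulac normalisation brings a return map with linear part $R$ to the form $R(ze^{T'+iT},\zeta e^{T'-iT})+O(|p|^N)$, with real polynomials $T,T'$ in $I$ of degree less than $(N-1)/2$. Conservation of flux forces $T'=0$. The coefficient $T_j$, the $j$-th Birkhoff invariant, is the coefficient of $I^j$ in $\tw(R^{-1}\Pi)$ plus a polynomial in the Taylor coefficients of $\Pi$ of degree at most $2j$.

Let $u_j=\Re(\chi_jw^{2j+2})+O(|w|^{2j+3})$ be harmonic. Adding $cu_j$ to the potential does not change the terms of degree at most $2j$ in (\ref{FL}). In degree $2j+1$ it adds the Hamiltonian vector field of $c\Im(\chi_jw^{2j+2})$ with respect to $|B_0|dx_1\wedge dx_2$, and the linearised flow preserves this form. Hence $T_j$ changes by a fixed non-zero multiple of $c\int_0^\ell\Im(\chi_j(\hat\alpha\hat\beta)^{j+1})ds$. The function $\hat\alpha\hat\beta$ is periodic and not identically zero. With $\chi_j=i\,\overline{(\hat\alpha\hat\beta)}^{\,j+1}$ we can therefore prescribe $T_1,T_2,\dots$ successively.
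\end{proof}

\section{Harmonic wave packets}
\subsection{Parameters}
We choose constants in the following order:
\begin{itemize}
\item $M=10^5$, and then a large $N_1$ depending on $\iota$;
\item a large integer $m_0$, depending on $N_1$ and on $B_0$ and its first derivatives along $\gamma$;
\item an integer $N_2\ge\max(22N_1,2m_0^2+1)$;
\item the family of Lemma \ref{NF} with $J=m_0^2-1$ and $N=2N_2+1$, restricted to $\max|\lambda_j|\le1$;
\item finally a small radius $r$.
\end{itemize}
For $n\ge0$ and $m\ge1$ we set
\begin{gather*}
\Lambda_n=r^{-10(7/5)^n},\qquad\delta_n=\Lambda_n^{-1},\qquad\delta_{-1}=1,\qquad\omega_m=r^{N_2}m^{-2N_1},\\
\eps_0=r^{N_2},\qquad\eps_{n+1}=r^{N_2}\Lambda_n^{-N_1}.
\end{gather*}
These numbers satisfy
\begin{equation}\label{eps}
\eps_n\le\Lambda_n^{-N_1/2},\qquad\eps_n^{3/2}\le\Lambda_n^{-N_1/14}\eps_{n+1},\qquad\eps_{n+1}\ge\Lambda_n^{-N_1-N_2}.
\end{equation}
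Stage $n$ of the iteration is responsible for the block of indices
\[
\mathcal B_0=\{m\ge m_0:m^2<\Lambda_0\},\qquad\mathcal B_n=\{m:\Lambda_{n-1}\le m^2<\Lambda_n\}\quad(n\ge1).
\]
We always write $k=m^2$. Note that $\omega_m\le\eps_n$ for $m\in\mathcal B_n$. Stage $n$ acts near the point $s^\circ$, where $s^\circ=s^0$ for even $n$ and $s^\circ=s^1$ for odd $n$.

Within a stage we write $\Lambda=\Lambda_n$. The symbol $o(1)$ refers to $r\to0$, and a quantity is \emph{negligible} if it is $O(\Lambda^{-N})$ for every $N$. Both notions are uniform in $n$ and in all other variables. Exponents $C$ in expressions $\Lambda^C$ depend only on $M$ and $\iota$. We choose $N_1$ much larger than all of them.

We use the scaled variables $y=(x_1,x_2)/r$. The \emph{tube} is the complex domain $|y|\le C_0$, $|\Im s|\le C_0r$ for a large fixed $C_0$. If $Y(p,s)$ is a family of solutions of (\ref{FL}) in the variables $y$, then $X(p,s)\in\C^3$ denotes the corresponding point in space. Let $Y^\lambda$ be the family belonging to $\varphi^\lambda$ with $Y^\lambda(p,0)=H^\lambda(rp)/r$. It differs by $O(r)$ from the linear solution of Definition \ref{ell}.

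\begin{defn}\label{adm}
Let $\varphi$ be a real harmonic potential, holomorphic on the tube, with $\varphi-\varphi^\lambda=O(|w|^3)$. Let $Y$ be a real family of its field lines on $\D_{2\delta_{n-1}}\times[0,\ell]$, holomorphic in $p$, with $Y(0,s)=0$. The pair $(\varphi,Y)$ is \emph{admissible at stage $n$} if the following hold.
\begin{enumerate}
\item[(A1)] The functions $Y$ and $B^s\circ X$ differ from those of $(\varphi^\lambda,Y^\lambda)$ by at most $r^{10}$ in $C^{2M}$.
\item[(A2)] On a fixed interval around $s^\circ$, the $i$-th $s$-derivatives of $\partial_sY$, $D_pY$ and $B^s\circ X$ are bounded by $C_i\Omega_n^i$ for all $i\geq0$. Here $\Omega_0=\Omega_1=1$ and $\Omega_n=\Lambda_{n-2}/r$ for $n\ge2$.
\end{enumerate}
\end{defn}
The constants $C_i$ do not depend on $n$ or $r$. They are determined in the proof of Proposition \ref{step}. In the rest of this section and in the next one we fix a stage and an admissible pair.

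\subsection{The centres of the packets}
Near $s^\circ$ we write $\hat\alpha=L\alpha e^{i(\chi_0-\theta_0)}$ and $\hat\beta=L\beta e^{i(\chi_0+\theta_0)}$, with real functions of $s$ such that $\alpha>\beta>0$ and $\alpha+\beta=1$. Thus $L$ is the major semi-axis, which is attained at $\theta=\theta_0$. Outside the next proof, $L,\alpha,\beta,\theta_0$ denote the values at $s^\circ$.

A packet will be largest at a point of the torus $|z|=|\zeta|=1$. This requires that the differential of its phase be a positive combination of $dz/z$ and $d\zeta/\zeta$ in the variables $p$. We need two packets which peak at the same point and whose product behaves like a power of $I$.

\begin{lem}\label{centres}
Let $|\tau|\le\pi/2$ and $|\mu|\le2r^{1/8}$. There are real numbers
\[
\theta_*=\theta_0+o(1),\qquad s_*=s^\circ+o(1),\qquad a_1=\alpha+o(1),\qquad a_2=\beta+o(1)
\]
and bounded null vectors $\xi_\pm$ such that at $p_*=(e^{i(\tau+\theta_*)},e^{i(\tau-\theta_*)})$, $s=s_*$ we have
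\begin{equation}\label{cov}
\begin{split}
r^{-1}\xi_+\cdot dX&=a_1\frac{dz}z+a_2\frac{d\zeta}\zeta+i\mu\frac{ds}r+O(\mu^2),\\
r^{-1}\xi_-\cdot dX&=(1-a_1)\frac{dz}z+(1-a_2)\frac{d\zeta}\zeta-i\mu\frac{ds}r+O(\mu^2).
\end{split}
\end{equation}
The errors are combinations of $dz$ and $d\zeta$ only. Moreover $a_1+a_2=1+O(r|\tau|)$, and $a_1-a_2$ is a uniformly Lipschitz function of $(|\tau|,\mu)$. All these data depend continuously on $Y$.
\end{lem}
\begin{proof}
\underline{Step 1:} We regard $\rho$ and $\theta$ as functions on $\C^3$ by inverting $X$. Their gradients are orthogonal to $B$. Let $G$ be the Gram matrix of these gradients and put
\[
F_1=\frac{G^{\rho\rho}}{\sqrt{\det G}},\qquad F_2=\frac{G^{\rho\theta}}{\sqrt{\det G}},\qquad\xi^0_\pm=r(1\mp iF_2)\nabla\rho\pm irF_1\nabla\theta ,
\]
with the root which is positive at real points. The vectors $\xi_\pm^0$ are null and orthogonal to $B$. Their sum corresponds to $2d\rho=dz/z+d\zeta/\zeta$.

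Let $\mathbf t=\partial_sX/(\partial_sX\cdot\partial_sX)$, which is parallel to $B$. Then $r^{-1}\mathbf t\cdot dX=ds/r+t_\rho d\rho+t_\theta d\theta$, where $t_\rho,t_\theta=O(r)$ together with their derivatives. The vectors
\[
\xi_\pm=\xi^0_\pm\pm i\mu\mathbf t+\frac{\mu^2\,\mathbf t\cdot\mathbf t}{2\,\xi_+^0\cdot\xi_-^0}\,\xi^0_\mp
\]
are null. They satisfy (\ref{cov}) with
\[
a_1+a_2=1-i(F_2-\mu t_\rho),\qquad a_1-a_2=F_1+\mu t_\theta .
\]
So $a_1$ and $a_2$ are real if we solve
\begin{equation}\label{sys}
\Re(F_2-\mu t_\rho)=0,\qquad\Im(F_1+\mu t_\theta)=0\qquad\text{at }\rho=i\tau
\end{equation}
for real $\theta$ and $s$.

\underline{Step 2:} The family $X^\lambda$ is an analytic function of $(rp,s)$. Together with (A1) this gives $F_i=F_i^0(\theta,s)+re^\rho F_i^1(\theta,s)+O(r^2)$ in $C^3$, with real coefficients. The linear solution yields
\[
F_1^0=\frac{\alpha^2+\beta^2-2\alpha\beta\cos2(\theta-\theta_0)}{\alpha^2-\beta^2},\qquad F_2^0=\frac{2\alpha\beta\sin2(\theta-\theta_0)}{\alpha^2-\beta^2}.
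\]
We claim that $F_1^1(\theta_0(s),s)=\pm LF^0_1(\theta_0(s),s)\,\mathfrak c(s)$, the sign depending on the choice of $\mathbf e$.

For $\varphi^\lambda$ the flux form is invariant under $R$ up to high order. Hence $B$ is a constant multiple of $(1+O(r^2))\nabla I\times\nabla\theta$. Also $r^2I=\psi_2+\psi_3+O(|w|^4)$. Consequently $F_1$ is a constant multiple of $|\nabla\psi|^2/(\psi|B|)$ with $\psi=\psi_2+\psi_3$, up to a relative error $O(r^2)$. At the point $\gamma+h\mathbf e$ we have
\[
\frac{|\nabla\psi|^2}\psi=4\psi_2(\mathbf e)\Big(1+2h\frac{\psi_3(\mathbf e)}{\psi_2(\mathbf e)}+O(h^2)\Big),\qquad|B|=|B_0(\gamma)|\big(1+h\gamma''\cdot\mathbf e+O(h^2)\big),
\]
where the second identity holds because $B$ is curl-free. The curve $\theta=\theta_0$ is tangent to this ray and $\partial_\theta F_1^0=0$ at $\theta_0$. The claim follows from (\ref{cdef}).

\underline{Step 3:} The functions $F_i,t_\rho,t_\theta$ are conjugated by $\tau\mapsto-\tau$. In particular they are real for $\tau=0$, and we may divide the second equation in (\ref{sys}) by $r\sin\tau$. The system becomes
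\[
F_2^0(\theta,s)=O(r),\qquad F_1^1(\theta,s)=O(r+|\mu|),
\]
where the right-hand sides are estimated in $C^1$ with respect to $(\theta,s,\tau)$, have bounded $\mu$-derivatives, and are even in $\tau$. By Step 2 and Lemma \ref{zeros}, the left-hand sides have a non-degenerate common zero at $(\theta_0(s^\circ),s^\circ)$. The implicit function theorem gives a locally unique solution. It is even in $\tau$, Lipschitz in $(\tau,\mu)$ and continuous in $Y$. At this solution $a_1-a_2=\alpha-\beta+o(1)$ and $a_1+a_2-1=\Im(F_2-\mu t_\rho)=O(r|\tau|)$.
\end{proof}

\subsection{Construction and estimates}
Let $m\in\mathcal B_n$, $|\tau|\le\pi/2$, and let $\nu$ be a real frequency with
\begin{equation}\label{nu}
1\le\frac{|\nu|}{k^{0.74}r^{-1/8}}\le2 .
\end{equation}
We apply Lemma \ref{centres} with $\mu=r^{1/4}\nu/k$. The exponents have been chosen so that
\begin{equation}\label{gaps}
\sqrt k\,\mu^2=o(1),\qquad\sqrt k\le\Lambda^{-1/80}|\nu|,\qquad r^{3/4}\Omega_n\le\Lambda^{-1/100}|\nu| .
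\end{equation}
For the last inequality with $n\ge2$ one uses $k\ge\Lambda_{n-2}^{7/5}$ and $r^{1/8}\ge\Lambda_{n-2}^{-1/80}$, which give $|\nu|/(r^{3/4}\Omega_n)\ge\Lambda_{n-2}^{0.0235}$.

Let $x_*=X(p_*,s_*)$, $y_*=Y(p_*,s_*)$ and $\hat x=(x-x_*)/r$. For $\xi=\xi_\pm$ put $\varrho=|\Re\xi|$, $\mathbf n=\Re\xi/\varrho$ and $\Xi=\mathbf n-r^{1/2}\hat x$. We define
\begin{equation}\label{Phi}
\Phi=\frac{\xi\cdot\hat x-r^{1/2}\varrho\,\hat x\cdot\hat x}{\Xi\cdot\Xi}=r^{-1/2}\Big(\frac{\bar\xi\cdot\Xi}{\Xi\cdot\Xi}-\varrho\Big),\qquad\tilde u=\frac{e^{k\Phi}}{k\sqrt{\Xi\cdot\Xi}} .
\end{equation}
The two formulas for $\Phi$ agree because $\xi+\bar\xi=2\varrho\mathbf n$ and $\bar\xi\cdot\mathbf n=\varrho$. Since $\bar\xi$ is null, $\tilde u$ is the Kelvin transform of a harmonic exponential, and so it is harmonic. The \emph{packets} are
\[
u_\pm=\tilde u-\mathcal J\tilde u\qquad(\xi=\xi_\pm),
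\]
where the operator $\mathcal J$ from Lemma \ref{CK} removes the $2$-jet along $\gamma$. Thus $u_\pm$ is harmonic and $u_\pm=O(|w|^3)$. We say that $u_\pm$ has frequency $\pm\nu$.

We use the longitudinal variable $t=r^{-3/4}(s-s_*)$, where $|\Re(s-s_*)|\le\ell/2$, and we put $t_0=r^{-1/100}$. The next two lemmas are stated for $u_+$. For $u_-$ one replaces $\nu$ by $-\nu$ and $a_i$ by $1-a_i$.

\begin{lem}\label{packet}
Let $\xi_\perp=(\xi\cdot e_1(s_*),\xi\cdot e_2(s_*))$.
\begin{enumerate}
\item[(i)] For complex $y,t$ with $|y|\le C_0$ and $|t|\le2t_0$ we have
\[
\Phi=\frac{i\nu t}k+\xi_\perp\cdot(y-y_*)-\varrho t^2+O(r^{1/5}),\qquad r\nabla\tilde u=(\xi+O(r^{1/5}))e^{k\Phi}.
\]
\item[(ii)] The packet is holomorphic on the tube, and the derivatives of positive order of $\Phi$ with respect to $\hat x$ are bounded there. On the part where $|t|\ge t_0/2$ the packet and each of its derivatives are negligible.
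\item[(iii)] For some $c>0$ we have $|e^{-i\nu t}\mathcal J\tilde u|\le Ce^{-k/2-ck(\Re t)^2}$ when $|y|\le C_0$, $|\Re t|\le\frac32t_0$ and $|\Im t|\le c$.
\end{enumerate}
\end{lem}
\begin{proof}
\underline{(i):} In this region
\[
\hat x=r^{-1/4}t\,\gamma'(s_*)+(y-y_*)_1e_1(s_*)+(y-y_*)_2e_2(s_*)+O(r^{0.48}).
\]
By (\ref{cov}), $\xi\cdot\gamma'(s_*)=i\mu+O(r)$, and hence $\mathbf n\cdot\gamma'(s_*)=O(r)$. It follows that $r^{1/2}\hat x\cdot\hat x=t^2+O(r^{0.48})$ and $\Xi\cdot\Xi=1+O(r^{0.48})$, while $|\hat x|=O(r^{-0.26})$. We insert this into the first formula in (\ref{Phi}) and into its gradient, and use $\mu r^{-1/4}=\nu/k$.

\underline{(ii):} On a tube of any fixed size, $\Xi=\Xi_0+O(r^{1/2})$ with the real vector $\Xi_0=\mathbf n-r^{-1/2}\Delta$, where $\Delta=\gamma(\Re s)-\gamma(s_*)$. We have $|\mathbf n\cdot\Delta|\le C|\Delta|^2+Cr|\Delta|$. As $\gamma$ is embedded, $|\Delta|$ is comparable to $r^{3/4}|\Re t|$. Hence $|\Xi_0|^2\ge1+cr^{1/2}(\Re t)^2-Cr^2$. The second formula in (\ref{Phi}) now gives holomorphy, the derivative bounds, and
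\[
\Re\Phi\le r^{-1/2}\varrho\,(|\Xi_0|^{-1}-1)+C\le C-c\min\big((\Re t)^2,r^{-1/2}\big).
\]
For $|t|\ge t_0/4$ we get $|\tilde u|\le\exp(-ckr^{-1/50})$. This is negligible because $\Lambda\le\max(r^{-10},k^{7/5})$. Lemma \ref{CK} transfers the bound to $\mathcal J\tilde u$, and Cauchy's estimates transfer it to the derivatives.

\underline{(iii):} By Lemma \ref{centres}, $\xi_\perp\cdot y_*=1+o(1)$ and $\varrho=1/L+o(1)$. Let $|y|\le c$ and $|t'-t|\le Cr^{1/4}$. Then (i) gives $\Re(\Phi(y,t')-i\nu t/k)\le-\frac12-\frac\varrho2(\Re t)^2$ if $c$ is small. Now apply Lemma \ref{CK}.
\end{proof}

Let $p(x)$ be the label of the field line through $x$, obtained by inverting $X$. For a harmonic function $u$ we set
\[
V=\frac{r^2\,\nabla p\cdot\nabla u}{B^s},\qquad V^s=\frac{r\,\nabla s\cdot\nabla u}{B^s},
\]
both evaluated at $X(p,s)$. The field lines of the potential $\varphi+ru$ are the curves $X(p(s),s)$ with
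\begin{equation}\label{label}
\frac{dp}{ds}=\frac1r\,\frac V{1+V^s}.
\end{equation}
For the packet $u_+$ we write $V=e^{i\nu t}\tilde V$, $V^s=e^{i\nu t}\tilde V^s$ and $\Theta=\Phi\circ X-i\nu t/k$.

To describe these functions we rotate $\theta$ so that $\theta_*=0$ and $p_*=(e^{i\tau},e^{i\tau})$. This does not affect the twist of a vector field. With $w_+=\alpha z+\beta\zeta$ and $w_-=\beta z+\alpha\zeta$, the \emph{model} of $u_\pm$ consists of the phase and the constant vector
\begin{equation}\label{model}
\Theta^0_\pm=e^{-i\tau}w_\pm-1-\frac{t^2}L,\qquad V^0_\pm=\frac{2e^{-i\tau}}{L^2|B_0(\gamma(s^\circ))|}\,\frac\partial{\partial w_\mp}.
\end{equation}
The model does not depend on $\nu$.

Let $d=|p-p_*|+|t|$. We write $f\in\mathcal S$ if the derivatives of order $j\le M$ of $z^{-\lfloor ka_1\rfloor}\zeta^{-\lfloor ka_2\rfloor}f$ with respect to $\arg z,\arg\zeta,t$ are bounded by $Ck^{j/2}e^{-ckd^2}$, for $1\le|z|=|\zeta|\le1+1/k$ and real $|t|\le t_0$. The letter $\eta$ stands for quantities of the form $e^{-cm_0}+o(1)$. For small $r$, the constants $c,C$ in these two conventions will depend only on $B_0$ and its first derivatives along $\gamma$.

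\begin{lem}\label{symbol}
Let $p\in\D_\delta$ with $\delta=\min(10/k,\delta_{n-1})$, and let $t$ be real with $|t|\le t_0$.
\begin{enumerate}
\item[(i)] We have $\Theta=a_1(e^{-i\tau}z-1)+a_2(e^{-i\tau}\zeta-1)-t^2/L+\Theta'$. At the centre $\Theta'=\partial_t\Theta'=0$ and $D_p\Theta'=O(\mu^2)$. The derivatives of $\Theta'$ of order $2,\dots,M+1$ are $o(1)$. In particular $|e^{k\Theta}|\le Ce^{-ckd^2}$.
\item[(ii)] The functions $\tilde V$, $\tilde V^s$ and $k^{-1}D_p\tilde V$ belong to $\mathcal S$. The differences $\tilde V-V^0e^{k\Theta}$ and $k^{-1}D_p\tilde V-(V^0\otimes D_p\Theta^0)e^{k\Theta}$ belong to $\eta\mathcal S$.
\item[(iii)] For every $i\geq0$ we have $|\partial_t^i\tilde V|+|\partial_t^i\tilde V^s|\le C_i(\Lambda^{-1/200}|\nu|)^i$.
\end{enumerate}
\end{lem}
\begin{proof}
\underline{(i):} The first derivatives at the centre are given by (\ref{cov}), because $r\nabla\Phi(x_*)=\xi$. The higher ones follow from Lemma \ref{packet}(i), Cauchy's estimates and (A1), since $Y$ is linear in $p$ and independent of $t$ up to $o(1)$. Now $2\Re(e^{-i\tau}z-1)=|z|^2-1-|z-e^{i\tau}|^2$, and $a_1,a_2$ are real and bounded below. Taylor's formula gives $\Re\Theta\le-cd^2+C/k+C\mu^2d$, and $k\mu^2d=o(1)\sqrt kd$ by (\ref{gaps}).

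\underline{(ii):} The first derivatives of $k\Theta-\lfloor ka_1\rfloor\log z-\lfloor ka_2\rfloor\log\zeta$ are $O(\sqrt k+kd)$, and the higher ones are $O(k)$. Hence $e^{k\Theta}\in\mathcal S$. By Lemma \ref{packet}(i) and (A1), the contribution of $\tilde u$ to $\tilde V$ is $e^{k\Theta}$ times an amplitude. Up to $o(1)$ in $C^{M+1}$, this amplitude is the gradient of $e^{-i\tau}w_\pm$ in the metric $|dy|^2=L^2dw_+dw_-$, divided by $|B_0(\gamma(s^\circ))|$. That is $V^0_\pm$. By Lemma \ref{packet}(iii), the contribution of $\mathcal J\tilde u$ and its derivatives are $O(e^{-k/3-ckt^2})$. It therefore lies in $e^{-k/4}\mathcal S$, and $k\ge m_0^2$. The function $\tilde V^s$ is treated in the same way.

\underline{(iii):} Put $\Omega'=1+r^{3/4}\Omega_n$. By (A2) and Lemma \ref{packet}, the $i$-th $t$-derivatives of the amplitude and of the contribution of $\mathcal J\tilde u$ are $O(\Omega'^i)$. The same holds for $\Theta$ if $i\ge2$. Moreover $k\partial_t\Theta=O(\sqrt k\cdot\sqrt kd)$ by (i), and $k\partial_t^i\Theta=O(k^{i/2})$ for $2\le i\le M$. For $i>M$ we have $k\partial_t^i\Theta=O((\Lambda^{1/M}\Omega')^i)$. The powers of $\sqrt kd$ are absorbed by the Gaussian, and the claim follows from (\ref{gaps}).
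\end{proof}

The conjugate packets $u_\pm^*$ satisfy the same estimates. They have the opposite frequency, the centre $(e^{-i\tau},e^{-i\tau})$, and the two exponents interchanged.

\section{The effect of the packets on the return map}
\subsection{Synthesis of a prescribed twist}
Let $\mathcal K$ be the set of formal series $g=\sum_{j\ge1}g_jI^j$ with real coefficients such that $|g|_m\le\omega_m$ for all $m$. For $n\geq0$ let $g^{(n)}$ be the part of $g$ in the windows $W_m$ with $m\in\mathcal B_n$, and let $g^{(-1)}$ be the part with $m<m_0$. We shall produce the twist $g^{(n)}$ from rotated copies of
\[
\mathcal F_k(I)=\sum_{j\ge0}f_{k,j}I^j,\qquad f_{k,j}=\frac{e^{-2k}k^{2j+2}}{j!\,(j+1)!}.
\]
The number $f_{k,j}/k$ is a product of two Poisson probabilities. Stirling's formula gives
\begin{equation}\label{Poisson}
f_{k,j}\ge c\quad(j\in W_m),\qquad f_{k,j}\le Ce^{-c|j-k|/m}\quad(j\ge0).
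\end{equation}

A \emph{label} is a triple $(m,l,\pm)$ with $m\in\mathcal B_n$ and $1\le l\le m_0m$. Its angle is $\tau_l=-\pi/2+\pi l/(m_0m)$. Two labels, with angles $\tau$ and $\tau'$, are \emph{close} if
\[
|m-m'|\le\Lambda^{1/1000}\qquad\text{and}\qquad\big||\tau|-|\tau'|\big|\le\Lambda^{1/2000}/\max(m,m').
\]
We give each label a frequency of the form $\nu=(-1)^h\exp(h\Lambda^{-1/400})$, $h\in\Z$, which satisfies (\ref{nu}) and has the sign of the label. At least $c\Lambda^{1/400}$ values are available, and a label is close to at most $Cm_0\Lambda^{3/2000}$ others. So we can choose the frequencies successively in such a way that distinct close labels have distinct frequencies. This choice is independent of $g$ and $Y$.

Let $K\ne0$ be the constant in (\ref{K}) below. We put
\begin{equation}\label{coef}
c_{m,l}=\frac{e^{4i\tau_l}}{4Km_0m}\sum_{j\in W_m}\frac{g_j}{f_{k,j}}\,e^{2ij\tau_l},\qquad A_{m,l}=|c_{m,l}|^{1/2},\qquad A'_{m,l}=\frac{c_{m,l}}{|c_{m,l}|^{1/2}},
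\end{equation}
with $A'_{m,l}=0$ if $c_{m,l}=0$. These numbers are continuous in $g$. By (\ref{Poisson}) and the discrete Parseval identity,
\begin{equation}\label{Pars}
\sum_l|c_{m,l}|^2\le\frac{C\omega_m^2}{m_0m}.
\end{equation}
With the packets $u_+,u_-$ belonging to the data $(m,\tau_l,\nu)$ of each label, we define the real harmonic function
\[
U_n=\hat U_n+\hat U_n^*,\qquad\hat U_n=\sum_{(m,l,\pm)}\big(r^{1/2}|\nu|\sqrt k\big)^{1/2}\big(A_{m,l}u_+\pm A'_{m,l}u_-\big).
\]
Let $Z_s$ be the flow of (\ref{label}) for $u=U_n$, with $Z_0=\id$.

\begin{prop}\label{key}
Let $g\in\mathcal K$. On $\D_{8\delta_n}$ the flow exists for $0\le s\le\ell$, and
\[
Z_s=\id+O(\Lambda^C\eps_n^{1/2}),\qquad Z_\ell=\id+Q+O(\Lambda^C\eps_n^{3/2}),\qquad Q=O(\Lambda^C\eps_n).
\]
For every $m'\ge1$ the vector field $Q$ satisfies
\begin{equation}\label{keyest}
|\tw Q-g^{(n)}|_{m'}\le\Big(C_1\eta\sum_{m\in\mathcal B_n}\frac1{(1+|m-m'|)^2}+\frac1\Lambda\Big)\min(\omega_{m'},\eps_n).
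\end{equation}
The constant $C_1$ depends only on $N_1$ and on $B_0$ and its first derivatives along $\gamma$.
\end{prop}

\subsection{Proof of Proposition \ref{key}}
We write $k'=m'^2$. Since $e^{-x}\le C(N_1)\min(1,x^{-N_1})$, we have
\begin{equation}\label{weights}
\omega_me^{-ck'/k}\le C\min(\omega_{m'},\eps_n)\quad(m\in\mathcal B_n),\qquad\eps_{n+1}e^{-\delta_nk'}\le C\min(\omega_{m'},\eps_n).
\end{equation}
By (\ref{Cauchy}), a holomorphic vector field of size $\Lambda^{-2}\eps_{n+1}$ on $\D_{\delta_n}$ is therefore an acceptable error in (\ref{keyest}). By (\ref{eps}) this applies to all negligible terms.

\medskip\noindent\underline{Step 1: The linear term.} The sum $U_n$ contains at most $Cm_0\Lambda$ packets. On $\D_{10\delta_n}$ its fields $V,V^s$ are $O(\Lambda^C\eps_n^{1/2})$. Picard iteration and Cauchy's estimates give the expansion of $Z_s$, with
\[
Z_\ell=\id+\frac1r\int_0^\ell V\,ds+Q+O(\Lambda^C\eps_n^{3/2}),\qquad Q=\frac1{r^2}\int_0^\ell D_pV(s)\int_0^sV(s')\,ds'ds-\frac1r\int_0^\ell V^sV\,ds .
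\]
We multiply the fields of each packet by a cut-off in $t/t_0$ which is supported in $|t|<t_0$ and equals $1$ for $|t|\le t_0/2$. By Lemma \ref{packet}(ii) this changes all integrals by negligible amounts. It preserves holomorphy in $p$ and the estimates of Lemma \ref{symbol}(ii),(iii). For a packet of frequency $\nu$ and any $N$,
\begin{equation}\label{parts}
\int_{-\infty}^te^{i\nu t'}\tilde V\,dt'=\frac{e^{i\nu t}}{i\nu}\sum_{j<N}\Big(\frac i\nu\Big)^j\partial_t^j\tilde V+\Big(\frac i\nu\Big)^N\int_{-\infty}^te^{i\nu t'}\partial_t^N\tilde V\,dt' .
\end{equation}
By Lemma \ref{symbol}(iii) the last term is $O(t_0\Lambda^{-N/200})$. Hence $\int_0^\ell V\,ds$ is negligible, and it remains to prove (\ref{keyest}).

\medskip\noindent\underline{Step 2: Frequencies which do not cancel.} The field $Q$ is a sum over ordered pairs of packets, conjugates included. Up to the coefficients, a pair contributes
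\[
r^{-1/2}\int D_pV_2(t)\int_{-\infty}^tV_1\,dt'dt-r^{-1/4}\int V_1^sV_2\,dt .
\]
If the two frequencies satisfy $\nu_1+\nu_2\ne0$, then $|\nu_1+\nu_2|\ge c\Lambda^{-1/400}\max(|\nu_1|,|\nu_2|)$ by construction. We insert (\ref{parts}) and integrate by parts in $t$. By Lemma \ref{symbol}(iii) each integration gains a factor $\Lambda^{-1/400}$. So these pairs are negligible.

\medskip\noindent\underline{Step 3: Cancelling frequencies, different labels.} If $\nu_1+\nu_2=0$, the two labels have the same frequency $\nu$. Denote their data by $(k,\tau,\mu)$ and $(\hat k,\hat\tau,\hat\mu)$. By (\ref{nu}) we have $k/3\le\hat k\le3k$, and we may assume $\hat k\le k$. We work on the torus $|z|=|\zeta|=1+1/k$ and use (\ref{parts}) with $N=M/2$. By Lemma \ref{symbol}(ii) and (\ref{gaps}), the remainder is $O(\Lambda^{-M/160})$. The sum equals $e^{i\nu_1t}(i\nu_1)^{-1}(\tilde V_1+o(1)\mathcal S)$, where $M/2$ derivatives are still controlled.

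Suppose that the labels are different. Then they are not close. If $||\tau|-|\hat\tau||>\Lambda^{1/2000}/m$, the product of the two Gaussians is at most $\exp(-c\Lambda^{1/1000})$ everywhere on the torus.

Otherwise $|k-\hat k|\ge\Lambda^{1/1000}\sqrt k$. The two packets oscillate in $\theta$ with frequencies $\pm k(a_1-a_2)+O(1)$ and $\pm\hat k(\hat a_1-\hat a_2)+O(1)$. We have $\hat k|\mu-\hat\mu|=|\mu||k-\hat k|$, and $a_1-a_2\geq c$. The Lipschitz property in Lemma \ref{centres} therefore shows that the sum of the two frequencies has modulus at least
\[
c|k-\hat k|-C\Lambda^{1/2000}\sqrt k\ge c'\Lambda^{1/1000}\sqrt k .
\]
We integrate by parts $M/2$ times in the mean over $\theta$ and gain $\Lambda^{-M/2000}=\Lambda^{-50}$.

In both cases the pair, including its coefficients, contributes at most $\Lambda^{-40}\omega_m$ to $\tw Q$ on the circle $|I|=(1+1/k)^2$. There are at most $\Lambda^3$ pairs. By (\ref{Cauchy}) and (\ref{weights}) their sum is an acceptable error. The same holds for the remainders of (\ref{parts}) when the two labels coincide.

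\medskip\noindent\underline{Step 4: A single label.} The pairs with cancelling frequencies within one label are
\[
(u_+,u_-),\qquad(u_+^*,u_-^*),\qquad(u_+,u_+^*),\qquad(u_-,u_-^*),
\]
in both orders. For such a pair, with centres $p_1,p_2$, we now put $d=|p-p_1|+|p-p_2|+|t|$. Let $\mathcal P$ be the class of functions $f$ for which the derivatives of order $j\le2$ of $I^{-k}f$ are bounded by $Ck^{j/2}e^{-ckd^2}$. The product of two functions from the respective classes $\mathcal S$ lies in $\mathcal P$. Indeed, for the first two pairs the exponents add up to $(k,k)+O(1)$. For the last two they add up to $(k,k)+O(1+k|\tau|)$, and $|\tau|\le Cd$.

Write $[V_1,V_2]=D_pV_2V_1-D_pV_1V_2$. By Step 3, the two orders together contribute the product of the respective numbers $A,\pm A'$ (or their conjugates) times
\[
\frac{\sgn\nu_1}i\,\sqrt k\int\big([\tilde V_1,\tilde V_2]+o(1)k\mathcal P\big)dt .
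\]
The terms containing $V^s$ are included in the error, because their relative size is $r^{1/4}|\nu|/k=|\mu|$.

We claim that we may replace $\tilde V_i$ by the model $V_i^0e^{k\Theta_i^0}$, at the cost of an error $\eta k\mathcal P$ in the integrand. By Lemma \ref{symbol}(ii) it suffices to show that $e^{k(\Theta_1+\Theta_2)}-e^{k(\Theta_1^0+\Theta_2^0)}\in o(1)\mathcal P$. Since $\sqrt k\mu^2=o(1)$, this follows once $\mathcal E=\Theta_1+\Theta_2-\Theta_1^0-\Theta_2^0$ satisfies
\[
|\mathcal E|\le o(1)d^2+C\mu^2d,\qquad|\partial\mathcal E|\le o(1)d+C\mu^2,\qquad|\partial^2\mathcal E|\le o(1).
\]
The remainders $\Theta'$ of Lemma \ref{symbol}(i) obey these bounds. For $(u_+,u_-)$ and its conjugate the linear parts cancel exactly. For $(u_+,u_+^*)$ they leave
\[
(a_1-\alpha)(z-\zeta)(e^{-i\tau}-e^{i\tau})+(a_1+a_2-1)(e^{i\tau}z+e^{-i\tau}\zeta-2).
\]
This obeys the bounds as well, because $a_1-\alpha=o(1)$, $a_1+a_2-1=O(r|\tau|)$ and $|z-\zeta|+|\tau|\le Cd$. The pair $(u_-,u_-^*)$ is analogous, and the claim is proved.

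We now compute the model. Put $b=|B_0(\gamma(s^\circ))|$. By (\ref{model}),
\[
\big[V_+^0e^{k\Theta_+^0},V_-^0e^{k\Theta_-^0}\big]=\frac{4ke^{-3i\tau}}{L^4b^2}\,e^{k(e^{-i\tau}(z+\zeta)-2)-2kt^2/L}\,\frac{\partial_z-\partial_\zeta}{\alpha-\beta}.
\]
We have $\langle(z+\zeta)e^{h(z+\zeta)}\rangle=2\sum_{j\ge0}h^{2j+1}I^{j+1}/(j!(j+1)!)$. Hence the twist of $i^{-1}\sqrt k\int_\R[\,\cdot\,,\cdot\,]dt$ equals
\begin{equation}\label{K}
Ke^{-4i\tau}\mathcal F_k(e^{-2i\tau}I),\qquad K=-\frac{4\sqrt{\pi L/2}}{L^4b^2(\alpha-\beta)} .
\end{equation}
The models of the pairs $(u_+,u_+^*)$ and $(u_-,u_-^*)$ contribute $\sgn\nu\,|c_{m,l}|$ times a function which depends only on $k$, $\tau$ and $s^\circ$. They cancel between the labels $(m,l,+)$ and $(m,l,-)$. For $(u_+,u_-)$ the sign of $\nu$ is compensated by the sign in front of $A'_{m,l}$. So the two labels together contribute
\begin{equation}\label{atom}
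2Kc_{m,l}e^{-4i\tau_l}\mathcal F_k(e^{-2i\tau_l}I)+\text{(the series with conjugate coefficients)}+\mathcal R_{m,l}
\end{equation}
to $\tw Q$. The integrations over $t$ and $\theta$ gain a factor $k^{-1/2}$ each. On the circle $I=(1+1/k)^2e^{i\vartheta}$ the error therefore satisfies
\begin{equation}\label{Rml}
|\partial_\vartheta^j(I^{-k}\mathcal R_{m,l})|\le C\eta\,|c_{m,l}|\,m^{1+j}\sum_\pm e^{-ck\dist(\vartheta,\pm2\tau_l)^2},\qquad j\le2 ,
\end{equation}
where the distance is taken in $\R/2\pi\Z$.

\medskip\noindent\underline{Step 5: Summation.} We sum (\ref{atom}) over $l$. By (\ref{coef}) the main terms give $\sum_{j\in W_m}g_jI^j$, together with terms of modulus at most $|g_j|f_{k,j'}/f_{k,j}$ at the indices $j'\ne j$ with $j'\equiv j\bmod m_0m$. For these indices $|j'-k|\ge(m_0-3)m$. By (\ref{Poisson}), the norm $|\cdot|_{m'}$ of the additional terms is at most
\begin{equation}\label{final}
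C\eta\,\omega_m(1+|m-m'|)^{-2}e^{-ck'/k}.
\end{equation}
Let $\mathcal R_m=\sum_l\mathcal R_{m,l}$. The functions $m\,e^{-ck\dist(\vartheta,\pm2\tau_l)^2}$ have bounded integrals, and their sum over $l$ is at most $Cm_0m$. The Cauchy--Schwarz inequality, (\ref{Pars}) and (\ref{Rml}) give
\[
\|\partial^j_\vartheta(I^{-k}\mathcal R_m)\|_{L^2(d\vartheta)}\le C\eta\,m^j\omega_m,\qquad j\le2 .
\]
For $j'\in W_{m'}$ we have $|j'-k|\ge m(|m-m'|-1)$, and the circle has radius $(1+1/k)^2$. By Parseval's identity $|\mathcal R_m|_{m'}$ is also bounded by (\ref{final}). Summing over $m\in\mathcal B_n$ and using (\ref{weights}) proves (\ref{keyest}).\qed

\section{A recursive construction}
\subsection{The iteration}
Fix $g\in\mathcal K$. We construct pairs $(\varphi_n,Y_n)$, admissible at stage $n+1$, and real vector fields $E_n=O(|p|^2)$ on $\D_{\delta_n}$. With $h_n=Y_n(\cdot,0)$ and $T_n=\tw E_n=\sum_jT_{n,j}I^j$, they will satisfy
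\begin{equation}\label{ind}
Y_n(p,\ell)=h_n\big(R(p+E_n(p))\big),\qquad|E_n|\le\delta_n,\qquad|E_n-(izT_n,-i\zeta T_n)|\le\eps_{n+1}
\end{equation}
on $\D_{\delta_n}$. Thus $E_n$ measures how far $h_n$ is from conjugating the return map to $R$.

To begin, we put $\lambda_j=r^{-2j}g_j$ for $j<m_0^2$, so that $|\lambda_j|\le r$, and we take $(\varphi_{-1},Y_{-1})=(\varphi^\lambda,Y^\lambda)$. By Lemma \ref{NF},
\begin{equation}\label{start}
E_{-1}=(izg^{(-1)},-i\zeta g^{(-1)})+O(r^{2N_2})\qquad\text{on }\D_1 .
\end{equation}
So (\ref{ind}) holds for $n=-1$. Stage $n\ge0$ is carried out only if
\begin{equation}\label{go}
\sup_j|T_{n',j}|<6\eps_{n'+1}\qquad\text{for all }-1\le n'<n .
\end{equation}

\begin{prop}\label{step}
If (\ref{go}) holds, then there are $Y_n$ and $E_n$ with the above properties for the potential $\varphi_n=\varphi_{n-1}+rU_n$. They depend continuously on finitely many coefficients of $g$. We have $Y_n(\D_{2\delta_n},s)\subset Y_{n-1}(\D_{10\delta_n},s)$ and $\|Y_n-Y_{n-1}\|_{C^{2M}}\le\Lambda_n^C\eps_n^{1/2}$. Moreover
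\begin{equation}\label{incr}
|T_n-T_{n-1}-g^{(n)}|_{m}\le\eta_{n,m}\min(\omega_m,\eps_n)\qquad(m\ge1),
\end{equation}
where the numbers $\eta_{n,m}$ are independent of $g$ and satisfy $\sum_{n\ge0}\eta_{n,m}\le\frac12$.
\end{prop}
\begin{proof}
\underline{Step 1: Conjugation.} We first show that $E_{n-1}=O(\Lambda\eps_n)$ on $\D_{9\delta_n}$. For $n=0$ this follows from (\ref{start}). For $n\geq1$ we bound the coefficients of $T_{n-1}$ with $j\le\Lambda$ by (\ref{go}). The others are $O(e^{-j\delta_{n-1}})$ by (\ref{ind}), so their contribution is negligible.

By Proposition \ref{key}, on $\D_{7\delta_n}$ we have
\[
R(\id+E_{n-1})\circ Z_\ell=R(\id+f),\qquad f=E_{n-1}+Q+O(\Lambda^C\eps_n^{3/2})=O(\Lambda^C\eps_n).
\]
We solve $R^{-1}v\circ R-v=f-[f]$ monomial by monomial, with $[v]=0$. The divisors are $e^{2\pi il\iota}-1$ with $l\ne0$. The Diophantine condition gives $v=O(\Lambda^C\eps_n)$ on $\D_{6\delta_n}$. Both $f$ and $v$ are real and vanish to second order at $0$, since $U_n=O(|w|^3)$. We define $Y_n$ on $\D_{5\delta_n}$ and $E_n$ on $\D_{3\delta_n}$ by
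\[
Y_n(p,s)=Y_{n-1}\big(Z_s(p+v(p)),s\big),\qquad R(\id+E_n)=(\id+v)^{-1}\circ R(\id+f)\circ(\id+v).
\]
Then $Y_n$ is a family of field lines of $\varphi_n$, and the first two statements of (\ref{ind}) hold. By Cauchy's estimates,
\begin{equation}\label{En}
E_n=[f]+O(\Lambda^C\eps_n^2).
\end{equation}
Consequently $T_n-T_{n-1}=\tw Q+O(\Lambda^C\eps_n^{3/2})$. By (\ref{eps}) this error is at most $\Lambda^{-2}\eps_{n+1}$. So (\ref{incr}) follows from (\ref{keyest}) and (\ref{weights}), with
\[
\eta_{n,m}=C_1\eta\sum_{\hat m\in\mathcal B_n}(1+|m-\hat m|)^{-2}+2\Lambda_n^{-1}.
\]
The sum over $n$ is at most $\frac12$ if $m_0$ is large and $r$ is small. This fixes $m_0$. Every operation used so far is continuous in $g$.

\underline{Step 2: Admissibility.} By (A1), Lemma \ref{packet} and Lemma \ref{symbol}(i), the fields $V,V^s$ of $U_n$ have $s$-derivatives of size $\Lambda^C\eps_n^{1/2}$ on $\D_{10\delta_n}$, up to order $2M-1$ and $2M$ respectively. Derivatives in $p$ cost powers of $\Lambda$ by Cauchy's estimates. Hence $Y$ and $B^s\circ X$ change by $O(\Lambda^C\eps_n^{1/2})$ in $C^{2M}$. By (\ref{eps}) these changes add up to less than $r^{10}$ over all stages. This proves (A1).

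For (A2), let $s$ be near the point at which stage $n+1$ acts, and let $p\in\D_{2\delta_n}$. For each $n'\le n$ the point $Y_n(p,s)$ lies in $Y_{n'-1}(\D_{10\delta_{n'}},s)$, where the exponentials $e^{k\Phi}$ of stage $n'$ are bounded. There the derivatives of order $j$ of $\nabla U_{n'}$ with respect to $(y,s)$ are at most $C_j\Lambda_{n'}^{-1}(\Lambda_{n'}/r)^j$. If $n'$ has the parity of $n$, they are even at most $C_j\Lambda_{n'}^{-1}$, by Lemma \ref{packet}(ii). The remaining stages have $n'\le n-1$. So the derivatives of order $j$ of $B^s$, and of the right-hand side of (\ref{FL}) in the variables $y$, are $O(\Omega_{n+1}^j)$ at these points. The constants involve neither $n$ nor the constants of (A2). Repeated differentiation of (\ref{FL}) and of its variational equation gives (A2).

\underline{Step 3: The dilation.} The map $R(\id+E_n)$ preserves the pull-back of the flux form by $h_n$. By (A1) this form is a constant multiple of $(1+o(1))dz\wedge d\zeta$. Let $\mathcal A(I)$ be the integral of a primitive over a $\theta$-circle in $\{z\zeta=I\}$. It depends only on $I$, and $\mathcal A'$ is constant up to a factor $1+o(1)$. The map changes the primitive by an exact form, so it preserves integrals over loops.

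By (\ref{En}), the image of the circle is $O(\Lambda^C\eps_n^2)$-close in $C^1$ to a $\theta$-circle over $I'=I\big((1+\dil f)^2+(\tw f)^2\big)$. Hence $I'-I=O(\Lambda^C\eps_n^2)$ for $|I|=(1+\delta_n)^2$, and therefore $\dil f=O(\Lambda^C\eps_n^2)$. Together with (\ref{En}) and (\ref{eps}) this proves the last statement of (\ref{ind}).
\end{proof}

\subsection{Proof of Theorem \ref{main}}
It remains to find $g$ for which the iteration never stops. Let $\chi:\R\to[0,1]$ be continuous, equal to $1$ on $(-\infty,4]$ and to $0$ on $[5,\infty)$. We put
\[
\chi_n(g)=\prod_{-1\le n'<n}\chi\Big(\eps_{n'+1}^{-1}\sup_j|T_{n',j}|\Big),
\]
with $\chi_n(g)=0$ if (\ref{go}) fails, and we define
\[
\mathcal G(g)=-(T_{-1}-g^{(-1)})-\sum_{n\ge0}\chi_n(g)\,(T_n-T_{n-1}-g^{(n)}).
\]
By (\ref{start}) and (\ref{Cauchy}) we have $|T_{-1}-g^{(-1)}|_m\le\omega_m/2$. With (\ref{incr}) it follows that $\mathcal G$ maps $\mathcal K$ into itself. Each summand is continuous, and the series converges uniformly in each coefficient. The set $\mathcal K$ is convex and compact in the product topology. By the Schauder--Tychonoff theorem there is $g\in\mathcal K$ with $\mathcal G(g)=g$, that is,
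\begin{equation}\label{fix}
T_{-1}+\sum_{n\ge0}\big(g^{(n)}+\chi_n\,(T_n-T_{n-1}-g^{(n)})\big)=0 .
\end{equation}
Suppose that $n\ge-1$ is the first index with $\sup_j|T_{n,j}|>4\eps_{n+1}$. Then $\chi_{n'}=1$ for $0\le n'\le n$, and (\ref{fix}) becomes
\[
T_n=-\sum_{n'>n}\big(g^{(n')}+\chi_{n'}(T_{n'}-T_{n'-1}-g^{(n')})\big).
\]
By (\ref{incr}) every coefficient on the right has modulus at most $\frac32\eps_{n+1}$, a contradiction. Hence all stages are carried out, and $E_n\to0$ uniformly on $\D_0$.

The families $Y_n$ converge in $C^{2M}(\D_0\times[0,\ell])$ to a real family $Y$ with $Y(p,\ell)=Y(Rp,0)$. It is $C^1$-close to the linear solution. Therefore
\[
\Psi(z,s)=X\big(R^{-s/\ell}(z,\bar z),s\big),\qquad R^{-s/\ell}(z,\zeta):=(e^{-2\pi i\iota s/\ell}z,e^{2\pi i\iota s/\ell}\zeta),
\]
maps $\{|z|<1\}\times\R/\ell\Z$ homeomorphically onto an open solid torus around $\gamma$. This torus lies in $X_{n-1}(\D_{10\delta_n}\times[0,\ell])$ for every $n$, where $|U_n|\le\Lambda_n^C\eps_n^{1/2}$. So the potentials $\varphi_n$ converge uniformly on it to a harmonic potential $\varphi$. Let $B=\nabla\varphi$.

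All corrections of the potential were $O(|w|^3)$, so that $B-B_0=O(|w|^2)$. By (A1), $B$ has no zeros. The curves $X(p,\cdot)$ are field lines of $B$, and they depend analytically on their initial point. Hence $\Psi$ is an analytic diffeomorphism, also across $s=0$. The map $(z,s)\mapsto\Psi(z/2,s)$ is the required embedding.\qed

\begin{rem}\label{jets}
Suppose that the given field $B_0$ already has the two simple zeros of Lemma \ref{zeros}, and that its first $J_1$ Birkhoff invariants vanish. Then all derivatives of $B$ along $\gamma$ up to order $2J_1+2$ can be made arbitrarily close to those of $B_0$. Indeed, for $\lambda=0$ Lemma \ref{NF} changes the potential only by $O(|w|^{2J_1+4})$, and $|\lambda_j|\le r$. The derivatives of order $i$ of $\sum_nrU_n$ along $\gamma$ are bounded by $\sum_n\Lambda_n^{C+2i}\eps_n^{1/2}$, which tends to zero with $r$ if $N_1$ is large enough in terms of $i$.
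\end{rem}

\appendix
\section{The Cauchy problem along the axis}
The ribbon $\{x_2=0\}$ is an analytic surface which is non-characteristic for the Laplacian near $\gamma$. By the Cauchy--Kovalevskaya theorem, analytic Cauchy data $(u,\partial_{x_2}u)$ on it determine a unique harmonic function near $\gamma$. If $u$ is harmonic near $\gamma$, let $\mathcal Ju$ be the harmonic function whose Cauchy data are the Taylor polynomials in $x_1$ of those of $u$, of degrees $2$ and $1$ respectively.

\begin{lem}\label{CK}
\begin{enumerate}
\item[(i)] For analytic periodic $\chi$ and $m\ge2$ there are harmonic functions near $\gamma$ of the form $\Re(\chi w^m)+O(|w|^{m+1})$ and $s+\Re(\chi w^2)+O(|w|^3)$.
\item[(ii)] We have $u-\mathcal Ju=O(|w|^3)$.
\item[(iii)] For every $C_0$ there are $C_0'$ and $C$ such that the following holds for small $r$ and all $s_0$ in a fixed complex neighbourhood of the real axis. Suppose that the Taylor coefficients of $u$ of degree at most $2$ in $y=(x_1,x_2)/r$ are holomorphic and bounded by $A$ for $|s-s_0|\le C_0'r$. Then $\mathcal Ju$ is holomorphic and bounded by $CA$ for $|y|\le C_0$, $|s-s_0|\le C_0r$.
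\end{enumerate}
\end{lem}
\begin{proof}
Let $f$ be analytic near $\gamma$. Suppose that its Cauchy data are $O(x_1^{m+1})$ and $O(x_1^m)$, and that $\Delta f=O(|w|^{m-1})$. Then $f=O(|w|^{m+1})$. Otherwise the lowest homogeneous part of $f$ in $(x_1,x_2)$ would be a non-zero planar harmonic polynomial with vanishing Cauchy data.

This proves (ii). It also proves (i), if we solve the Cauchy problem with the data of the stated leading terms, because $\Delta\Re(\chi w^m)=O(|w|^{m-1})$ and $\Delta s=O(|w|)$.

For (iii) we dilate the coordinates around $(0,s_0)$ by the factor $C_0'r$. On the unit polydisc the Laplacian becomes an operator with uniformly bounded holomorphic coefficients, for which the ribbon is uniformly non-characteristic. The data are bounded by $CA$ there. By the linear Cauchy--Kovalevskaya theorem \cite[Section 9.4]{Ho}, the solution is holomorphic and bounded by a fixed multiple of the data on a polydisc of radius $c_0>0$, where $c_0$ is independent of the data, of $r$ and of $C_0'$. We take $C_0'=C_0/c_0$.
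\end{proof}

\end{document}
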